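\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,textcomp}
\usepackage[matrix,arrow]{xy}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Pic}{\mathrm{Pic}}
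\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Gh}{\widehat{\Gamma}}

\title[Hodge-theoretic mirror symmetry for Fano threefolds]{Hodge-theoretic mirror symmetry\\ for Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth Fano threefold, we identify the quantum cohomology ring, the quantum connection and the $\Gh$-lattice with the Jacobian ring, the Gauss--Manin connection and the lattice of integral cycles of its compactified Landau--Ginzburg model. In particular, Katzarkov--Kontsevich--Pantev Conjecture holds fiber by fiber.
\end{abstract}

\maketitle

\section*{Introduction}

The mirror partner of a smooth Fano threefold $X$ is built from a Laurent polynomial $\mathsf{p}(x,y,z)$ by compactifying its level sets. The result is a commutative diagram
$$
\xymatrix{
(\CC^*)^3\ar@{-->}[rr]\ar[d]_{\mathsf{p}}&&Y\ar[d]^{\w}\ar@{^{(}->}[rr]&&Z\ar[d]\\
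\CC\ar@{=}[rr]&&\CC\ar@{^{(}->}[rr]&&\PP^1}
$$
in which $Z$ is a smooth compact threefold, $\w$ is a projective morphism whose general fiber $F$ is a $K3$ surface, and $\Omega=\frac{dx}{x}\wedge\frac{dy}{y}\wedge\frac{dz}{z}$ extends to a volume form on $Y$. We take for $\mathsf{p}$ a \emph{standard} polynomial of $X$ with its constant term removed. If $-K_X$ is very ample, this means any Minkowski polynomial whose period is the regularized quantum period of $X$. Such polynomials exist and are related by mutations \cite{ACGK,CCGK}. For the other seven families, the standard polynomials are recalled below. Thus $X$ determines $(Y,\w)$ up to flops.

Katzarkov, Kontsevich and Pantev \cite{KKP17} conjectured that the Hodge numbers of a Fano variety can be read off from its Landau--Ginzburg model. Cheltsov and Przyjalkowski \cite{CP} proved this for all $105$ families of Fano threefolds, building on \cite{Ha,P13,ILP}. Their theorem amounts to the equalities
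\begin{equation}
\label{eq:CP}\tag{$\heartsuit$}
h^{1,2}(X)=\sum_{\lambda\in\CC}\big(\rho_\lambda-1\big),\qquad \dim H^{\ev}(X)=\dim H^3(Y,F),
\end{equation}
where $\rho_\lambda$ is the number of irreducible components of $\w^{-1}(\lambda)$.

These equalities are the numerical trace of a stronger prediction. Let $QH^*(X)$ be the small quantum cohomology ring, odd classes included, with all Novikov variables equal to~$1$. On the mirror side, consider the twisted de Rham cohomology and the Jacobian ring
$$
\cH^k=\mathbb{H}^k\Big(Y,\big(\Omega_Y^\bullet[u],\,u\,d-d\w\wedge\big)\Big),\qquad
\Jac^k=\mathbb{H}^k\Big(Y,\big(\wedge^{-\bullet}T_Y,\,\iota_{d\w}\big)\Big).
$$
Contraction with $\Omega$ identifies $\Jac^k$ with $\cH^{k+3}/u\cH^{k+3}$.

\begin{conjecture*}[Katzarkov--Kontsevich--Pantev \cite{KKP08}, Iritani \cite{I09}]
The quantum connection on $H^*(X)[u]$ is isomorphic to the Gauss--Manin connection on $\cH^*$, and the $\Gh$-integral structure corresponds to the integral homology of the pair $(Y,F)$.
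\end{conjecture*}

The related problem of comparing $QH^*(X)$ with the Jacobian ring is raised in the introduction of \cite{CP}.

The conjecture is known for toric Fano manifolds \cite{Gi,I09}. There are versions for the ambient cohomology of toric complete intersections \cite{I11,RS}, and the equality of Hodge numbers for these varieties is proved in \cite{HL}. For Fano threefolds, the quantum periods computed in \cite{CCGK} identify the differential submodules generated by $1$ and by $[\Omega]$. These submodules miss the odd cohomology, and often a part of the even one: for $(\PP^1)^3$ they have rank $4$ out of $8$. Doran, Harder, Katzarkov, Ovcharenko and Przyjalkowski \cite{DHKOP} strengthened the second equality in \eqref{eq:CP} to Dolgachev--Nikulin duality. In Picard rank one, Golyshev and Zagier \cite{GZ} proved the Gamma conjecture, and Przyjalkowski \cite{P26} described the isolated critical points of $\w$.

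We prove the following result for all $105$ families.

\begin{maintheorem*}
Let $X$ be a smooth Fano threefold, and let $(Y,\w)$ be its Landau--Ginzburg model as above. Then there is an isomorphism of $\CC[u]$-modules
$$
\Phi\colon H^*(X)[u]\longrightarrow\cH^*
$$
that maps $1$ to $[\Omega]$ and $H^{i,j}(X)$ into $\cH^{3+j-i}$, and has the following properties.
\begin{enumerate}
\item It identifies the quantum connection with the Gauss--Manin connection, and it preserves the pairings up to a constant factor.
\item Modulo $u$, it is an isomorphism of rings $QH^*(X)\cong\Jac^*$ that maps $c_1(X)$ to $\w$.
\item It identifies the lattice $H_3(Y,F;\ZZ)$ with the $\Gh$-lattice $K^0(X)$, and the Seifert form with the Euler form up to sign.
\end{enumerate}
\end{maintheorem*}

In particular, each equality in \eqref{eq:CP} splits into one equality for every fiber. Let the subscript $\lambda$ denote the generalized $\lambda$-eigenspace of the quantum multiplication by $c_1(X)$, and let $Y_{(\lambda)}\subset Y$ be the preimage of a small disc around $\lambda$.

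\begin{corollary*}
The critical values of $\w$ are exactly the eigenvalues of the quantum multiplication by $c_1(X)$, and for every $\lambda\in\CC$ one has
$$
\dim H^{1,2}(X)_\lambda=\rho_\lambda-1,\qquad \dim H^{\ev}(X)_\lambda=\dim H^3\big(Y_{(\lambda)},F\big).
$$
\end{corollary*}

To reach the classes that the quantum period misses, we deform $\mathsf{p}$ over the whole K\"ahler moduli space of $X$. There one period generates all of the even quantum connection, and \eqref{eq:CP} shows that it fills $\cH^3$. The odd cohomology is then located by a study of the non-isolated critical points of $\w$. The proof relies on the classification and on \cite{CP,DHKOP}, so it is not a new proof of \eqref{eq:CP}. It does not address Laurent polynomials outside the standard mutation class.

The plan of the paper is as follows. Section~\ref{sec:proof} reduces Main Theorem to the existence of a suitable deformation of $\mathsf{p}$. Sections~\ref{sec:rank1}--\ref{sec:products} construct it for $103$ families and treat the last two directly. Appendix~\ref{sec:appendix} contains two lemmas on compactifications in families.

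\medskip

\textbf{Notation and conventions.}
We work over $\CC$. Families are numbered as in \cite{CP}, and $\rho$ is the Picard rank of $X$. Integral homology groups and the topological $K$-group $K^0(X)$ are taken modulo torsion. We put $\Gamma_c=\{|x|=|y|=|z|=1\}$ and $\Gamma_+=\RR_{>0}^3$, and we use the abbreviations
$$
v=1+x+y,\qquad s=1+x+y+z,\qquad b=(1+x)(1+y),\qquad r=\frac{(1+z)^2}{z},
$$
$$
h_1=\frac{v^6}{xy^2},\qquad h_2=\frac{v^4}{xy},\qquad h_3=\frac{v^3}{xy},\qquad h_4=\frac{b^2}{xy},\qquad h_5=\frac{vb}{xy}.
$$

\section{The proof}
\label{sec:proof}

\subsection{Quantum connection.}

Let $M=\mathrm{Hom}(H_2(X,\ZZ),\CC^*)$. A point $q\in M$ is \emph{positive} if all $q^\beta$ are positive. A class $a\in H^2(X)$ gives an invariant vector field $\partial_a$ on $M$. The quantum connection is
$$
\nabla_a=\partial_a-\frac{1}{u}\,a\star_q,\qquad \nabla_{u\partial_u}=u\partial_u+\frac{1}{u}\,c_1\star_q+\frac{\deg-3}{2}.
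$$
Main Theorem concerns its restriction to $q=1$. The Poincar\'e pairing between the fibers over $u$ and $-u$ is horizontal.

Let $\mathcal{R}$ be the ring generated over $\CC[M][u]$ by the operators $u\partial_a$ and $u^2\partial_u$. By Hard Lefschetz, the ring $H^{\ev}(X)$ is generated by $H^2(X)$. Induction on the degree shows that the same holds for every product $\star_q$, and that
$$
\cA=H^{\ev}(X)\otimes\CC[M][u]
$$
is generated by $1$ as an $\mathcal{R}$-module.

A \emph{period} is a multivalued horizontal linear functional on $\cA$. We recall their description from \cite{I09}. They are the functionals $\Pi_E$ with $E\in K^0(X)\otimes\CC$, where
\begin{equation}
\label{eq:period}
u^{\frac32}\Pi_E(1)=\int_X e^{-\log q}\,u^{c_1}\,\Gh_X\,(2\pi i)^{\frac{\deg}{2}}\mathrm{ch}(E)+o(1)\qquad\text{as}\ u\to+\infty.
\end{equation}
Here $\Gh_X=\prod\Gamma(1+\delta_i)$, and $\delta_i$ are the Chern roots of $T_X$. The group $\pi_1(M)=\Pic(X)$ acts on periods by tensoring with line bundles. The form dual to the Poincar\'e pairing is a constant multiple of the Euler form $\chi$. Finally, $u^{3/2}\Pi_{\cO_\pt}(1)=(2\pi i)^3G_X((-u)^{-c_1}q)$, where
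$$
G_X(q)=1+\sum_{\beta}\big\langle\psi^{c_1\cdot\beta-2}[\pt]\big\rangle_{0,1,\beta}\,q^\beta.
$$

\subsection{Twisted de Rham cohomology.}

We use the following standard facts about a projective function $\w$ on a smooth variety, see \cite{S99,S08} and \cite[\S3.2]{KKP08}.

\begin{enumerate}
\item[(B1)] The $\CC[u]$-module $\cH^k$ is free. The part of $\cH^k/u\cH^k=\Jac^{k-3}$ that is supported over $\lambda$ has dimension $\dim H^k(Y_{(\lambda)},F)$.
\item[(B2)] For $u\ne0$, integration of $u^{k/2-p}e^{-\w/u}\alpha$, where $\alpha$ is a $p$-form, makes $\cH^k$ dual to $H_k(Y,\{\mathrm{Re}\,\w/u\gg0\})\cong H_k(Y,F)$. This defines the Gauss--Manin connection. We write $\Pi_\sigma$ for the functional given by a cycle $\sigma$.
\item[(B3)] There is a perfect horizontal $\CC[u]$-valued pairing between $\cH^k$ at $u$ and $\cH^{6-k}$ at $-u$. Modulo $u$, it is the Frobenius form on $\Jac^*$ given by Serre duality. Up to a constant, it is dual to the Seifert form, which is the intersection number of a cycle turned through the angle $\pi$ with another cycle. The Seifert form is unimodular.
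\item[(B4)] In a smooth family, the connection and the pairing are algebraic. Modulo $u$, the operator $-u\nabla_a$ is the multiplication by the Kodaira--Spencer class $\kappa(a)\in\Jac^0$, and $u\nabla_{u\partial_u}$ is the multiplication by $\w$.
\end{enumerate}

The ring $\Jac^*$ is a product of local rings, one for each connected component of the critical locus of $\w$.

\subsection{Numerical input.}

\begin{theorem}[{\cite{CP}, \cite[Proposition~1.2 and Theorem~1.4]{DHKOP}}]
\label{thm:input}
The following assertions hold.
\begin{itemize}
\item[(i)] One has $H^3(Z,\QQ)=0$. The spaces $H^k(Y,F)$ have dimensions $h^{1,2}(X)$, $2\rho+2$, $h^{1,2}(X)$ for $k=2,3,4$ and vanish otherwise, and \eqref{eq:CP} holds.
\item[(ii)] Suppose that $\rho\geqslant2$ and $h^{1,2}(X)>0$. Then $\w$ has exactly one reducible fiber, except for the families \textnumero $2.1$, $2.3$, $2.5$, $2.10$, where it has two. On the model constructed in \cite{CP}, all other fibers have isolated singularities.
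\item[(iii)] Let $V\subset H_2(F,\ZZ)$ be the annihilator of the image of $H^2(Z,\ZZ)$. Then $V$ has rank $\rho+2$. Up to sign, its discriminant is that of $\Pic(X)$ with the form $c_1\cdot a\cdot a'$.
\end{itemize}
\end{theorem}

Assertion (ii) is read off from the case analysis in \cite{CP}, where the other fibers appear as crepant partial resolutions of normal surfaces. For (iii), the image of $H^2(Z,\ZZ)$ is shown in \cite{DHKOP} to be Dolgachev--Nikulin dual to $\Pic(X)$. This image is primitive, since by Tsen's theorem every Galois invariant divisor class on the geometric generic fiber is defined over $\CC(\lambda)$.

\subsection{Potentials.}

\begin{definition}
A \emph{potential} of $X$ is a Laurent polynomial $f_q(x,y,z)$ whose coefficients are non-negative linear combinations of the monomials $q^\beta$, such that $f_1$ is standard and the following conditions hold.
\begin{itemize}
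\item[(P)] The constant term of $e^{tf_q}$ is $G_X(t^{c_1}q)$.
\item[(G)] For $q$ in a non-empty open set of positive points, one has
$$
\int_{\Gamma_+}e^{-f_q/u}\,\Omega=\int_Xe^{-\log q}\,u^{c_1}\,\Gh_X+o(1)\qquad\text{as}\ u\to+\infty.
$$
\item[(S)] There are a connected \'etale neighborhood $B$ of $1\in M$ and a smooth family $\cY\to B$ with $\cY_1=Y$ that is fiberwise birational to $B\times(\CC^*)^3$. The function $f_q$ gives a projective morphism $\cY\to B\times\CC$ whose critical locus is proper over $B$, and $\Omega$ is a relative volume form on $\cY$.
\end{itemize}
\end{definition}

Condition (G) is the mirror symmetric Gamma conjecture, see \cite{I23}. We often write potentials with their constant terms, which are to be removed. This affects neither (G) nor~(S).

\begin{remark}
\label{rem:flops}
Any two models $Y$ are connected by flops over $\CC$, see \cite{Ko89}. These flops extend to a family by \cite[Theorem~11.10]{KM}. The new family is again projective, because in all our constructions the divisor classes of $\cY_1$ extend to $\cY$. So it is enough to check (S) for one model. Note also that a real $3$-cycle can be moved off any complex curve. Hence $\Gamma_c$ and $\Gamma_+$ give cycles on every model, and the set of integrals of $e^{-\w/u}\Omega$ over integral cycles does not depend on the model.
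\end{remark}

\subsection{The positive cycle.}

\begin{lemma}
\label{lem:phase}
Suppose that $f_q$ has non-negative coefficients, $f_1$ is standard, and (P) holds. Then $u^{-3/2}\int_{\Gamma_+}e^{-f_q/u}\Omega=\Pi_E(1)$ for some $E\in K^0(X)\otimes\CC$. If $q$ is positive and $\alpha\in H^{\ev}(X)[u]$ satisfies $\Pi_{\cO_\pt}(\alpha)=0$ at $q$ for all $u$, then $\Pi_E(\alpha)=0$ at $q$ as well. If (G) holds, then $E=\cO_X$.
\end{lemma}

\begin{proof}
Take $P\in\mathcal{R}$ and a positive point $q$. Then $P(u^{-3/2}e^{-f_q/u})=u^{-3/2}ge^{-f_q/u}$, where $g$ is a polynomial in $u$ and in the monomials of $f_q$. We claim that if the integral of $ge^{-f_q/u}\Omega$ over $\Gamma_c$ vanishes for all $u$, then so does its integral over $\Gamma_+$.

In logarithmic coordinates, $f_q$ is proper and strictly convex on $\Gamma_+$. So it has a unique critical point $x_0$ there, which is non-degenerate. Translate $\Gamma_c$ so that it passes through $x_0$. On this torus, $\mathrm{Re}\,f_q$ is maximal exactly along the orbit of $x_0$ under the finite group that fixes all monomials of $f_q$. This group also fixes $g$. Thus, as $u\to-0$, the asymptotic expansion of the integral over $\Gamma_c$ is a non-zero multiple of the stationary phase series at $x_0$. Hence this series vanishes.

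The same series is the expansion of the integral over $\Gamma_+$ as $u\to+0$. That integral is the Laplace transform of a real analytic function on $(f_q(x_0),\infty)$ with a convergent Puiseux expansion at the endpoint. The Puiseux expansion must be zero, so the function is zero. This proves the claim.

By (P) and the claim, $P\cdot1\mapsto P\big(u^{-3/2}\int_{\Gamma_+}e^{-f_q/u}\Omega\big)$ is a well-defined period with the required vanishing property. The last assertion follows from \eqref{eq:period}, because the classes $e^{-\log q}$ span $H^{\ev}(X)$.
\end{proof}

For the rest of this section we assume that $X$ has a potential.

\subsection{Even cohomology.}

\begin{proposition}
\label{prop:even}
For every $q\in B$, the rule $P\cdot1\mapsto P[\Omega]$ defines an isomorphism
$$
\Phi_q\colon H^{\ev}(X)[u]\to\cH^3(\cY_q).
$$
These isomorphisms are horizontal, and modulo $u$ they are ring isomorphisms. They match $\Gamma_+$ with $\cO_X$, the cycle $\Gamma_c$ with $\cO_\pt$, and the Seifert form with $\pm\chi$.
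\end{proposition}

\begin{proof}
Let $\Bbbk=\CC(B)(u)$. We first show that $\Pi_{\cO_\pt}$ is injective on $\cA\otimes\Bbbk$. If it kills $\alpha$, then so does $\Pi_{\cO_X}$ by Lemma~\ref{lem:phase}. By analytic continuation, so does $\Pi_L$ for all $L$ in a subgroup of finite index in $\Pic(X)$. These line bundles span $K^0(X)\otimes\CC$, so $\alpha=0$.

Thus the derivatives of the function $\Pi_{\cO_\pt}(1)=\Pi_{\Gamma_c}([\Omega])$ span a $\Bbbk$-space of dimension $2\rho+2$. On the other hand, the topology of the pair $(\cY_q,F)$ does not depend on $q$, by (S) and Ehresmann's theorem. So $\cH^3(\cY_q)$ has rank $2\rho+2$ by Theorem~\ref{thm:input}(i). It follows that, over $\Bbbk$, the class $[\Omega]$ generates $\cH^3$ and has the same annihilator as $1\in\cA$. An operator in this annihilator kills all periods of $[\Omega]$ on all of $B$, by continuity. Therefore $\Phi_q$ is well defined for every $q\in B$. For $u\neq0$ it is bijective, being a generically bijective map of flat bundles.

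The two pairings differ by a horizontal endomorphism $\theta$ of $\cA\otimes\Bbbk$. Its action on periods commutes with a subgroup of finite index in $\Pic(X)$. The invariants of this subgroup are spanned by $\cO_\pt$. Hence $\Pi_{\cO_\pt}\circ(\theta-c)=0$ for some $c\in\CC$, and $\theta=c$ by injectivity. So the Seifert form is proportional to $\chi$. The factor is $\pm1$, because $\Gamma_+\cdot\Gamma_c=\pm1$ and $\chi(\cO_X,\cO_\pt)=1$.

Now $\Phi_q$ is a map of free $\CC[u]$-modules of equal rank that preserves perfect pairings up to a constant. So it is an isomorphism. By (B4), modulo $u$ it intertwines $a\star_q$ with $\kappa(a)$, and $c_1\star_q$ with $\w$. Since $H^2(X)$ generates the even quantum cohomology, $\Phi_q$ is multiplicative modulo~$u$.
\end{proof}

\subsection{Integral cycles.}

\begin{proposition}
\label{prop:lattice}
The image $\Lambda\subset K^0(X)\otimes\CC$ of $H_3(Y,F;\ZZ)$ is $K^0(X)$.
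\end{proposition}

\begin{proof}
By Remark~\ref{rem:flops}, the lattice of integral periods at a point of $B$ depends only on its image in $M$. The fundamental group of a Zariski open subset of $M$ surjects onto $\pi_1(M)$. Hence $\Lambda$ is preserved by $\Pic(X)$. So it contains $\cO_\pt$ and all line bundles. In particular, it lies in $K^0(X)\otimes\QQ$.

The boundary map $\partial\colon\Lambda\to V$ satisfies the usual identity
$$
\partial E\cdot\partial E'=\pm\big(\chi(E,E')+\chi(E',E)\big).
$$
By Serre duality, the right-hand side is, up to sign, the Mukai pairing of the restrictions of $E$ and $E'$ to an anticanonical $K3$ surface. This form has rank $\rho+2=\mathrm{rk}\,V$. So we may identify $V\otimes\QQ$ with $\QQ\oplus\Pic(X)_\QQ\oplus\QQ$ in such a way that $\partial E$ is the Mukai vector of the restriction of $E$. In particular, $V$ contains $\partial\cO_X=(1,0,1)$.

Move $\Gamma_c$ to a region where one vertex monomial of $f_1$ dominates. There it is isotopic to a torus fibered over a large circle $\{|f_1|=R\}$. Let $\gamma\subset F$ be the fiber. Then $\gamma\in V$, because every divisor on $Z$ is linearly equivalent to one that misses $(\CC^*)^3$. Moreover, $\gamma\cdot\partial E=\pm\chi(E,\cO_\pt)=\pm\mathrm{rk}\,E$, so $\gamma=\pm(0,0,1)$.

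Thus $V=U\oplus N$, where $U$ is the hyperbolic plane, and $N\subset\Pic(X)_\QQ$ is a lattice that contains $c_1(E)$ for all $E\in\Lambda$. Then $N\supset\Pic(X)$, and Theorem~\ref{thm:input}(iii) gives $N=\Pic(X)$. So every $E\in\Lambda$ has integral rank and integral $c_1$.

Let $C\in K^0(X)$ have zero rank and zero $c_1$. Then $\chi(E,C)$ depends only on $\mathrm{rk}\,E$ and $c_1(E)$, so it is an integer for all $E\in\Lambda$. As $\Lambda$ is unimodular, we get $C\in\Lambda$. Such classes and line bundles generate $K^0(X)$. Hence $K^0(X)\subset\Lambda$, and equality holds since both lattices are unimodular.
\end{proof}

\subsection{Odd cohomology.}

Write $A$ for the algebra $QH^{\ev}(X)\cong\Jac^0$.

\begin{lemma}
\label{lem:semisimple}
The modules $\cH^2$ and $\cH^4$ have dual bases in which $\nabla_{u\partial_u}=u\partial_u+\w/u$. The algebra $A$ acts semisimply on $\Jac^{-1}$ and on $H^{2,1}(X)$.
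\end{lemma}

\begin{proof}
A component $S$ of $\w^{-1}(\lambda)$ has a class $[S]\in\cH^2$, and $\nabla_{u\partial_u}[S]=u^{-1}\lambda[S]$. Curves in the fibers give classes in $\cH^4$ with the same property. Omit one component of each fiber. By Zariski's lemma, the remaining components and their hyperplane sections have a non-degenerate intersection matrix. By Theorem~\ref{thm:input}(i), they give bases of $\cH^2$ and $\cH^4$.

Take a small disc in $B$ through $1$ with tangent vector $a$. Since $H^1(F)=0$, the constant space $H^2(\cY_q,F;\QQ)$ is the direct sum of the subspaces spanned by the components of the individual reducible fibers. On the punctured disc these subspaces do not depend on $q$. So the corresponding critical values $\lambda_j(q)$ are single-valued and bounded, hence holomorphic on the disc. The closures of the components are relative divisors $\mathcal{S}$ with $u\nabla[\mathcal{S}]=-d\lambda_j\,[\mathcal{S}]$, and their classes span $\cH^2$ at $q=1$. By (B4), the operator $\kappa(a)$ is diagonalizable on $\Jac^{-1}$.

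For real $a$, the operator $a\star$ on $H^{2,1}(X)$ is self-adjoint with respect to the definite Hermitian form $i\int\alpha\wedge\bar\beta$, so it is diagonalizable too. It remains to recall that $H^2(X)$ generates $A$.
\end{proof}

Call a character of $A$ \emph{odd} if it occurs in $H^{2,1}(X)$ or in $\Jac^{-1}$.

\begin{lemma}
\label{lem:odd}
An odd character is a non-reduced point of $\mathrm{Spec}\,A$. The corresponding connected component of the critical locus has positive dimension.
\end{lemma}

\begin{proof}
Suppose that a supercommutative Frobenius algebra has even part $\CC$ and non-zero odd part. Then $\alpha\beta=1$ for some odd $\alpha$ and $\beta$, so $\alpha=\alpha^2\beta=0$, which is absurd. This proves the first assertion, and its analogue for every product $\star_q$.

Let $p$ be an isolated critical point, with Milnor number $\mu$ and character $\varepsilon$. It contributes nothing to $\Jac^{-1}$. Trivialize $\cY$ near $p$, with fiber coordinates $\xi_i$. By Proposition~\ref{prop:even}, the Milnor algebra of $p$ is generated by the functions $\partial_a\w$. So the differentials of $\partial_a\w$ and $\partial_{\xi_i}\w$ span $T_p^*Y$. This means that $(\xi,q)\mapsto d_\xi\w$ is a submersion at $p$. By Sard's theorem, for general $q$ near $1$ the point $p$ splits into $\mu$ non-degenerate critical points.

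By Proposition~\ref{prop:even}, for such $q$ all characters of $(H^{\ev}(X),\star_q)$ close to $\varepsilon$ are reduced points. So they do not occur in $H^3(X)$. By continuity of the spectrum, neither does $\varepsilon$.
\end{proof}

\begin{lemma}
\label{lem:connected}
A fiber $S$ of $\w$ contains at most one positive-dimensional connected component of the critical locus.
\end{lemma}

\begin{proof}
Let $\nu\colon\widetilde{S}\to S$ be the disjoint union of resolutions of the reduced components of $S$. Then $\nu_*\omega_{\widetilde{S}}\subset\omega_S\cong\cO_S$ is the ideal of a subscheme $N\subset\mathrm{Sing}(S)$, and outside $N$ the fiber has du Val singularities. It is enough to show that $N$ is connected.

We have $h^0(\cO_S)=1$, since $R^1\w_*\cO_Y=R^1\w_*\omega_Y$ is torsion free \cite{Ko86}. Therefore
$$
h^0(\cO_N)\leqslant1+h^1\big(\omega_{\widetilde{S}}\big).
$$
The map $H^3(Z)\to H^3(S)$ is surjective by the decomposition theorem, because $H^3(F)=0$. The map $H^3(S)\to H^3(\widetilde{S})$ is surjective, because $\nu$ is a homeomorphism outside curves. So $H^3(\widetilde{S})=0$ by Theorem~\ref{thm:input}(i), which gives $h^1(\omega_{\widetilde{S}})=0$.
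\end{proof}

\begin{proposition}
\label{prop:reduction}
If $X$ has a potential, then Main Theorem holds for $X$.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:even} and~\ref{prop:lattice}, it remains to define $\Phi$ on $H^3(X)$. It is enough to find an isomorphism of $A$-modules $H^{2,1}(X)\cong\Jac^{-1}$. Indeed, extend it to $H^{1,2}(X)$ by duality. The product of two odd classes is determined by the module structure and the Frobenius form, so we get an isomorphism of rings. The quantum connection on $H^3(X)$ is $u\partial_u+u^{-1}c_1\star$, so the bases of Lemma~\ref{lem:semisimple} lift it to an isomorphism of connections.

Both modules are semisimple and have the same dimension. Thus we are done if there is at most one odd character. If $\rho=1$, then $\dim A=4$, and $c_1\star$ has a simple eigenvalue (see Section~\ref{sec:rank1}). So $\mathrm{Spec}\,A$ has at most one non-reduced point, and Lemma~\ref{lem:odd} applies.

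Let $\rho\geqslant2$ and $h^{1,2}(X)>0$. Applying Lemma~\ref{lem:odd} to the model of Theorem~\ref{thm:input}(ii), we see that every odd character lies over a reducible fiber. By Lemma~\ref{lem:connected}, each such fiber carries just one. This leaves only the families \textnumero $2.1$, $2.3$, $2.5$, $2.10$, which are settled in Lemma~\ref{lem:two}.
\end{proof}

The Corollary follows from part (2) of Main Theorem, (B1) and the proof of Lemma~\ref{lem:semisimple}.

\subsection{Scheme of the proof.}

We construct potentials for $17$ families in Section~\ref{sec:rank1}, for $57$ families in Section~\ref{sec:small}, for $5$ families in Section~\ref{sec:dP}, for $21$ families in Section~\ref{sec:ci}, and for $3$ families in Subsection~\ref{sub:678}. The families \textnumero $9.1$ and $10.1$ are treated in Subsection~\ref{sub:910}.

\section{Fano threefolds of Picard rank $1$}
\label{sec:rank1}

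If $X$ has index $1$, put $f_q=q\mathsf{p}$, where $\mathsf{p}=s^6/(xyz)$ for the sextic double solid. For the del Pezzo threefold $B_d$ of degree $d\leqslant5$, the quadric and $\PP^3$, take
$$
z+\frac{qh_d}{z},\qquad y+z+\frac{q(1+x)^2}{xyz},\qquad x+y+z+\frac{q}{xyz},
$$
respectively. If $i$ is the index, then $f_{t^i}$ is a torus translate of $tf_1$. So (S) holds for the trivial family over the $t$-line. Condition (P) is the period condition \cite{P13,CCGK}.

By \cite{GZ}, the threefold $X$ satisfies Gamma Conjecture I. In the form given in \cite[\S3]{GGI}, this says the following. The spectral radius $T$ of $c_1\star$ is a simple eigenvalue. Up to powers of the variable, $G_X(t^{c_1})$ grows like $e^{Tt}$ as $t\to+\infty$, and the periods that are bounded by $e^{-T/u}$ as $u\to+0$ are the multiples of $\Pi_{\cO_X}$.

Let $T'$ be the minimum of $f_1$ on $\Gamma_+$. Moving $\Gamma_c$ through the point of minimum, we get $G_X(t^{c_1})\leqslant e^{T't}$, so $T\leqslant T'$. The period $\Pi_E$ of Lemma~\ref{lem:phase} decays like $e^{-T'/u}$. Hence $E=c\,\cO_X$ for some constant $c$. Comparing the coefficients of $(\log u)^3$ in \eqref{eq:period}, we see that $c\cdot(-K_X)^3$ is the normalized volume of the polytope dual to the Newton polytope of $f_1$. This volume is invariant under mutations \cite{ACGK}, and it equals $(-K_X)^3$ by the toric degenerations of \cite{ILP}. Thus $c=1$, and (G) holds.

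\section{Fano threefolds with small toric degenerations}
\label{sec:small}

Suppose that $X$ is toric, or is a smoothing of a toric Fano threefold $X_0$ with ordinary double points. By \cite{Ga}, for $\rho\geqslant2$ this covers the families
$$
2.12,\quad 2.17,\quad 2.19\text{--}2.36,\quad 3.7,\quad 3.10\text{--}3.31,\quad 4.1\text{--}4.12,\quad 5.2,\quad 5.3,
$$
and one has $\Pic(X)=\Pic(X_0)$. Let $\widehat{X}\to X_0$ be a projective small toric resolution with exceptional curves $C_1,\ldots,C_n$. Its toric divisors $D_m$ are indexed by the vertices $m$ of the fan polytope. The torus $M$ is cut out in the corresponding torus of $\widehat{X}$ by the equations $q^{C_i}=1$. Following Batyrev \cite{Ba}, let $f_q=\sum c_m(q)\mathbf{x}^m$ be the restriction to $M$ of Givental's potential of $\widehat{X}$.

Every facet polynomial of $f_q$ is a linear trinomial or, since $q^{C_i}=1$, a product of two binomials. So $f_1$ is a Minkowski polynomial, and (S) holds by Lemma~\ref{lem:reflexive}.

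The only lattice points on the boundary of the fan polytope are its vertices, so the mirror map of $\widehat{X}$ is trivial. By \cite{Gi}, the constant term of $e^{f_q}$ is $G_{\widehat{X}}|_M$. By the theorem of Li and Ruan \cite{LR}, in the form of \cite[Theorem~1.1]{IX}, the quantum connection of $\widehat{X}$ along $M$ induces that of $X$ on $W^\perp/W$, where $W$ is spanned by the classes $[C_i]$. The flat section with leading term $[\pt]$ is computed recursively from $c_1\star$. So it lies in $W^\perp$ and maps to the same section for $X$. Hence $G_{\widehat{X}}|_M=G_X$, which is (P).

Let us prove (G). The computation is in the spirit of \cite{AGIS}. Write $f_q/u=\sum e^{-a_m}\mathbf{x}^m$, so that $\omega=\sum a_mD_m$ equals $c_1\log u-\log q$. Let $\xi_m$ be independent random variables with $\mathbf{P}(\xi_m>t)=\exp(-e^t)$, so that $\mathbf{E}\,e^{\tau\xi_m}=\Gamma(1+\tau)$. Then
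$$
\int_{\Gamma_+}e^{-f_q/u}\,\Omega=\mathbf{E}\,\mathrm{Vol}\big\{\eta\in\RR^3\ \big|\ \langle m,\eta\rangle<a_m+\xi_m\ \text{for all}\ m\big\}.
$$
Put $\xi=\sum\xi_mD_m$. Up to an error $o(1)$, we may assume that all $|\xi_m|$ are less than a small multiple of $\log u$. Then $\omega+\xi$ becomes nef after flopping the curves on which it is negative. So the volume is
$$
\frac16(\omega+\xi)^3+\frac16\sum_{i=1}^n\max(0,-\xi\cdot C_i)^3.
$$
The mean of the first term is $\int_{\widehat{X}}e^\omega\Gh_{\widehat{X}}$. Next, $\xi\cdot C_i$ has the form $\xi_1-\xi_2+\xi_3-\xi_4$. It is a sum of two independent logistic variables, whence $\mathbf{P}(-\xi\cdot C_i>t)=-\frac{d}{dt}\frac{t}{e^t-1}$. Thus each node contributes
$$
\int_0^\infty\frac{t^2\,dt}{e^t-1}=2\zeta(3).
$$
On the other hand, $X$ and $\widehat{X}$ have the same $c_1$, the same cubic form on $H^2(X)$ and, by Riemann--Roch, the same $c_2$ on $H^2(X)$. Furthermore, $c_3(X)=c_3(\widehat{X})-2n$, and $c_3$ enters $\Gh$ with the coefficient $-\zeta(3)$. Therefore
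$$
\int_Xe^\omega\Gh_X=\int_{\widehat{X}}e^\omega\Gh_{\widehat{X}}+2n\zeta(3),
$$
which gives (G).

\section{Families \textnumero $2.1$, $2.3$, $2.5$, $2.10$, $2.14$}
\label{sec:dP}

Here $X$ is a divisor of class $H_1+H_2$ in $B_d\times\PP^1$, for $d=1,2,3,4,5$, respectively. It is the blow up of $B_d$ along an elliptic curve $C$. Put
$$
f_q=(1+z)\Big(q_1h_d+\frac{q_2}{z}\Big).
$$

For $d\geqslant3$, the Newton polytope is the union of a prism and a pyramid over a reflexive polygon. So $f_1$ is a Minkowski polynomial, and Lemma~\ref{lem:reflexive}(a) gives (S). For $d\leqslant2$, the polynomial $f_1$ is the standard one, and (S) follows from Lemma~\ref{lem:mmp} with $W=\PP^2\times\PP^1$. (In \cite[\S2.1]{CP} the factor $1+z$ is misprinted with exponent $6$. The pencil studied there differs from ours by the sign of $q_1$, which plays no role in the computation.)

Let $e_k$ be the constant term of $h_d^k$. Then $G_{B_d}=\sum e_kq^k/k!^2$, while the constant term of $e^{f_q}$ is
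$$
\sum_{k,l}\frac{(k+l)!}{k!^2\,l!^2}\,e_k\,q_1^kq_2^l.
$$
So (P) is the quantum Lefschetz theorem \cite{CG}.

To prove (G), put $\varphi(\tau)=\int_{\RR_{>0}^2}h_d^{-\tau}\frac{dx\,dy}{xy}$. This is the Mellin transform of a real period of the elliptic pencil $h_d$. Hence it extends to $\mathrm{Re}\,\tau>-1$ with a single pole at $0$, and it is bounded in vertical strips away from the pole. The Mellin transforms in $q$ of the integrals $\int_{\Gamma_+}e^{-f_q}\Omega$ for $B_d$ and for $X$ are
$$
\Gamma(\tau)^2\varphi(\tau)\qquad\text{and}\qquad\frac{\Gamma(\tau_1)^2\varphi(\tau_1)\,\Gamma(\tau_2)^2}{\Gamma(\tau_1+\tau_2)}.
$$
Invert the second transform and move both contours to $\mathrm{Re}\,\tau_i=-\frac12$. Up to $o(1)$, only the iterated residue at the origin remains. By (G) for $B_d$, this residue equals
$$
\int_{B_d\times\PP^1}\frac{\Gh_{B_d\times\PP^1}\,q_1^{-H_1}q_2^{-H_2}}{\Gamma(H_1+H_2)}=\int_X\Gh_X\,e^{-\log q}.
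$$
This proves (G). Compare the Laplace transform argument in \cite{GI}.

\begin{lemma}
\label{lem:two}
For $d\leqslant4$, the $A$-modules $H^{2,1}(X)$ and $\Jac^{-1}$ are isomorphic.
\end{lemma}

\begin{proof}
As in the proof of Proposition~\ref{prop:reduction}, there are two odd characters $\varepsilon_1$ and $\varepsilon_2$. Let $\varepsilon_1$ belong to the fiber $(1+z)(h_d+1/z)=0$. By \cite{CP}, this fiber has two components, so $\varepsilon_1$ occurs once in $\Jac^{-1}$. The fiber is singular along the curve $\{z=-1,\,h_d=1\}$, and $\kappa(H_2)=1/z$ on the torus. So $\varepsilon_1(H_2)=-1$.

The operator $H_2\star$ on $H^3(X)$ counts rational curves of anticanonical degree $1$ that meet $H_2$ positively. These are the fibers of the exceptional divisor over $C$. Hence, up to sign, the form $(H_2\star\alpha,\beta)$ is the pull-back of the intersection form under the surjection $H^3(X)\to H^1(C)$. So $H_2\star$ has rank $2$. As $h^{1,2}(X)>1$, it has a kernel, which forces $\varepsilon_2(H_2)=0$. Therefore $\varepsilon_1$ occurs once in $H^{2,1}(X)$. The multiplicities of $\varepsilon_2$ then agree by \eqref{eq:CP}.
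\end{proof}

\section{Complete intersections in toric varieties}
\label{sec:ci}

Consider a projective toric orbifold whose toric divisors $D_i$ are split into groups $I_0,\ldots,I_c$. Suppose that all sums $L_j=\sum_{i\in I_j}D_i$ are nef, and that $L_1,\ldots,L_c$ are Cartier. Let $X$ be a smooth threefold that is cut out by sections of $L_1,\ldots,L_c$, misses the orbifold locus, and has the same class group as the ambient space. Givental's model is the function $\sum_{i\in I_0}x_i$ on the variety
$$
\prod_ix_i^{D_i\cdot\beta}=p^\beta\quad\big(\beta\in H_2(X,\ZZ)\big),\qquad\sum_{i\in I_j}x_i=1\quad(1\leqslant j\leqslant c).
$$

\begin{theorem}[{\cite{Gi,CCIT}, \cite[Theorem~5.7]{I11}}]
\label{thm:ci}
Let $q=q(p)$ be the mirror map. Up to the exponential factor that removes the linear term, the series
\begin{equation}
\label{eq:series}
\sum_\beta\frac{\prod_{j\geqslant1}(L_j\cdot\beta)!}{\prod_i(D_i\cdot\beta)!}\,p^\beta
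\end{equation}
is $G_X(q)$, and for small positive $p$ the oscillatory integral over the positive part of Givental's model is $u^{3/2}\Pi_{\cO_X}(1)$. One has $q=p$ if every non-zero effective class $\beta$ with $L_0\cdot\beta=0$ is negative on at least two of the divisors $D_i$.
\end{theorem}

The table below gives such a presentation for $21$ families, see \cite{MM,CCGK} for their geometry. We write divisor classes as linear forms in the coordinates $k,l,m,n,j$ of $\beta$, so that $p^\beta=p_1^kp_2^lp_3^mp_4^np_5^j$. An exponent indicates repetition. The last column is Givental's model, after each hyperplane $\sum_{I_j}x_i=1$ has been parametrized by homogeneous coordinates. In each row, the multinomial theorem shows that the constant term of the exponential is \eqref{eq:series}.

\begin{center}\small\renewcommand\arraystretch{1.42}
\begin{tabular}{|c||c|c|c|}
\hline
\textnumero & $D_i$ & $L_1,\ldots,L_c$ & Laurent polynomial\\
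\hline\hline
$2.2$ & $k^2,\ l^3,\ k+2l$ & $2k+4l$ & $p_1\frac{s^2}{x}+p_2\frac{s^4}{yz}$\\ \hline
$2.4$ & $k^2,\ l^4$ & $k+3l$ & $p_1s+p_2\frac{s^3}{xyz}$\\ \hline
$2.6$ & $k^3,\ l^3$ & $2k+2l$ & $s^2\big(\frac{p_1}{xy}+\frac{p_2}{z}\big)$\\ \hline
$2.7$ & $k^2,\ l^5$ & $k+2l,\ 2l$ & $p_1v+p_2\frac{rv^2}{xy}$\\ \hline
$2.8$ & $k^3,\ l,\ l-k,\ k+l$ & $2k+2l$ & $s^2\big(\frac{p_1z}{xy}+\frac{p_2}{z}\big)$\\ \hline
$2.9$ & $k^3,\ l^4$ & $k+l,\ k+2l$ & $v(1+z)\big(\frac{p_1}{z}+\frac{p_2v}{xy}\big)$\\ \hline
$2.11$ & $k^3,\ l^2,\ l-k$ & $k+2l$ & $s\big(\frac{p_1z}{xy}+\frac{p_2s}{z}\big)$\\ \hline
$2.13$ & $k^3,\ l^5$ & $(k+l)^2,\ 2l$ & $b\big(\frac{p_1}{y}+\frac{p_2r}{x}\big)$\\ \hline
$2.15$ & $k,\ l^4,\ k-l$ & $k+2l$ & $p_1s+p_2\frac{s^2}{xyz}$\\ \hline
$2.16$ & $k^3,\ l^3,\ l-k$ & $k+l,\ 2l$ & $v\big(\frac{p_1}{xy}+p_2r\big)$\\ \hline
$2.18$ & $k^2,\ l^3,\ k+l$ & $2k+2l$ & $v^2\big(\frac{p_1}{x}+\frac{p_2}{yz}\big)+z$\\ \hline
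$3.1$ & $k^2,\ l^2,\ m^2,\ k+l+m$ & $2k+2l+2m$ & $s^2\big(\frac{p_1}{x}+\frac{p_2}{y}+\frac{p_3}{z}\big)$\\ \hline
$3.3$ & $k^2,\ l^2,\ m^3$ & $k+l+2m$ & $s\big(p_1+\frac{p_2}{z}+\frac{p_3s}{xy}\big)$\\ \hline
$3.4$ & $k^2,\ l^2,\ m,\ m-l,\ k+m$ & $2k+2m$ & $s^2\big(\frac{p_1}{x}+\frac{p_3}{y}\big)+\frac{p_2y}{z}$\\ \hline
$3.6$ & $k^2,\ l^2,\ m^2,\ m-l$ & $k+2m$ & $s\big(p_1+\frac{p_3s}{xy}\big)+\frac{p_2y}{z}$\\ \hline
$3.8$ & $k,\ l^2,\ k-l,\ m^3$ & $k+2m$ & $s\big(p_1+\frac{p_3s}{xy}\big)+\frac{p_2}{z}$\\ \hline
$3.9$ & $k^3,\ l,\ m,\ 2k\pm(l-m)$ & $4k$ & $x+y+\frac{p_1r^2}{xy}+\frac{p_2}{z}+p_3z$\\ \hline
$5.1$ & \begin{tabular}{c}$k,\ l,\ m,\ j^2,\ n-j,$\\ $l+n,\ m+n,\ k-n$\end{tabular} & $k+l+m+n$ & $v\big(p_1+\frac{p_2}{x}+\frac{p_3}{y}+\frac{p_4(1+z)}{xy}\big)+\frac{p_5}{z}$\\ \hline\hline
$3.2$ & $k^2,\ l^2,\ m^2,\ m-k-l$ & $l+2m$ & $\frac{p_1}{z}+p_3(1+p_2v+z)\frac{v^2}{xy}$\\ \hline
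$3.5$ & $k^2,\ l^3,\ m^2,\ m-k-l$ & $(l+m)^2$ & $\frac{p_1}{z}+p_3(1+p_2b+z)\frac{b}{xy}$\\ \hline
$4.13$ & $k^2,\ l^2,\ n^2,\ m,\ m-k-l$ & $l+m+n$ & $\frac{p_1}{z}+p_3(1+p_2v+z)\frac{v}{y}+p_4\frac{v}{x}$\\ \hline
\end{tabular}
\end{center}

\subsection{Ambient spaces.}

The nef cone of the ambient space is spanned by the coordinate forms, with the following exceptions.
\begin{itemize}
\item For the double covers \textnumero $2.2$, $2.8$, $2.18$, $3.1$, $3.4$, it is spanned by $\{k,k+2l\}$, $\{k,k+l\}$, $\{l,k+l\}$, $\{k,l,k+l+m\}$, $\{k,l,k+m\}$, respectively.
\item For \textnumero $3.9$, take the GIT quotient polarized by $3k+l+m$. Then $X$ is the conic bundle $\xi\eta=f_4(x_0,x_1,x_2)$ with two disjoint sections of normal degree $-2$.
\item For \textnumero $5.1$, take the blow up of $\PP^4$ in three points and then in the plane through them. Then $X$ is the proper transform of a quadric through the points.
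\end{itemize}
The ambient space is singular only for \textnumero $2.2$ and $3.9$, and there $X$ misses the singular locus.

\subsection{Mirror maps.}

Above the double line, the condition for $q=p$ holds. Indeed, $L_0$ is ample except for \textnumero $2.8$, $3.1$, $3.4$, $5.1$. In the first three of these cases, a non-zero effective class of degree zero is negative on the pair of divisors $\{l,l-k\}$, $\{m,m\}$, $\{m,m-l\}$, respectively. In the case \textnumero $5.1$, it is a sum of lifts of the lines that join the three points. So it is negative on the divisor over the plane and on the proper transform of a coordinate hyperplane.

In the last three rows, the effective classes of degree zero are those whose only non-zero coordinate is $l$. Their contribution to the mirror map is $\sum_{l\geqslant1}(-1)^{l-1}p_2^l/l$ times the divisor $m-k-l$. Thus
$$
q_1=\frac{p_1}{1+p_2},\qquad q_2=\frac{p_2}{1+p_2},\qquad q_3=p_3(1+p_2),\qquad q_4=p_4.
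$$
After the substitution $z\mapsto(1+p_2)z$, the term $p_1/z$ becomes $q_1/z$, and $p_3(1+p_2v+z)$ becomes $q_3(1+q_2(v-1)+z)$. The same holds with $b$ in place of $v$.

So in every row we obtain a Laurent polynomial $f_q$ with non-negative coefficients. It satisfies (P) and (G) by Theorem~\ref{thm:ci}.

\subsection{Compactifications.}

For \textnumero $2.2$, the polynomial $f_1$ is the standard one. Condition (S) follows from Lemma~\ref{lem:mmp}, applied to $\PP^3$ with the four coordinate planes and the plane $s=0$.

In all other rows the Newton polytope is reflexive, and the facet polynomials are products of $A$-polynomials in the sense of Appendix~\ref{sec:appendix}. For instance, for \textnumero $2.4$ they are, up to symmetry and monomial factors,
$$
(1+x+y)^3,\qquad x+y+z,\qquad(x+y)\Big(q_1+q_2\frac{(x+y)^2}{xyz}\Big).
$$
Listing the facets in the same way in each row, one finds the following.
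\begin{itemize}
\item The polynomial $f_1$ is a Minkowski polynomial. So it is standard by (P).
\item For \textnumero $2.6$, $2.8$, $2.9$, $2.11$, $2.15$, $3.1$, $3.3$, all facets are plain. In the other rows, every edge of length at least $2$ lies on a plain facet. The only exception is the edge $r^2/(xy)$ for \textnumero $3.9$, whose dual edge has length $3$.
\item An edge polynomial fails to be a power of one binomial only for \textnumero $3.2$, $3.4$, $3.5$, $4.13$, $5.1$. Such an edge lies at height $0$ in $z$, and its dual edge has length $1$. The facet below it is a triangle whose apex is the monomial containing $z^{-1}$.
\end{itemize}
Thus (S) holds by Lemma~\ref{lem:reflexive}.

\section{Fano threefolds of Picard rank at least $6$}
\label{sec:products}

Here $X=\PP^1\times S$, where $S$ is a del Pezzo surface of degree $d\leqslant5$, and $h_d+z+1/z$ is a standard polynomial.

\subsection{Families \textnumero $6.1$, $7.1$, $8.1$.}
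\label{sub:678}

For $d\geqslant3$, the surface $S$ is deformation equivalent to the toric weak del Pezzo surface whose rays pass through the boundary lattice points of the Newton polygon of $h_d$. Apply Theorem~\ref{thm:ci} with $c=0$. By \cite{CL,CLLT}, the mirror map turns Givental's potential of this surface into a Laurent polynomial $h_q$ whose edge polynomials are, up to monomials, products of binomials $1+q^\beta\mathbf{x}^m$. At $q=1$ we recover $h_d$ without its constant term. So $f_q=h_q+z+q_0/z$ satisfies (P) and (G). Its Newton polytope is a bipyramid, and (S) holds by Lemma~\ref{lem:reflexive}(c).

\subsection{Families \textnumero $9.1$ and $10.1$.}
\label{sub:910}

Let $d\leqslant2$. Let $h\colon R\to\CC$ be the relatively minimal elliptic surface defined by $h_d$ with its constant term removed. It has one nodal fiber, and one fiber $h^{-1}(\lambda_0)$ of type $\mathrm{II}^*$ for $d=1$ or $\mathrm{III}^*$ for $d=2$.

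We may take for $Y$ the fiberwise compactification of $(R\times\CC^*,\,h+z+1/z)$ that adds two copies of $h^{-1}(\infty)\times\CC$. Near them $\w$ is a trivial fibration. So restriction and the K\"unneth formula identify all the data of $(Y,\w)$ with the tensor products of the data of $(R,h)$ and $(\CC^*,z+1/z)$. The case of $\PP^1$ is known \cite{I09}. Thus it is enough to prove the analogue of Main Theorem for $S$ and $(R,h)$.

Write $H^*(S)=H'\oplus E$, where $H'=\langle1,c_1,[\pt]\rangle$ and $E=c_1^\perp\subset H^2(S)$. The Bertini or Geiser involution acts by $1$ on $H'$ and by $-1$ on $E$. So $H'$ is a subalgebra, and $E\star E\subset H'$. By monodromy invariance, $H'$ acts on $E$ through a character $\varepsilon$. Then $\alpha\star\beta=(\alpha,\beta)\theta$ for $\alpha,\beta\in E$, where $\theta$ is dual to $\varepsilon$. Associativity gives $\varepsilon(\theta)=0$. Hence $\varepsilon(c_1)$ is a multiple eigenvalue of $c_1\star$ on $H'$.

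The module $\cH^2(R)$ has rank $12-d$. The components of $h^{-1}(\lambda_0)$ span a non-degenerate submodule $E'[u]$ of rank $9-d$, on which $\nabla_{u\partial_u}=u\partial_u+\lambda_0/u$. Its orthogonal complement $\cH'$ has rank $3$ and contains $[\Omega]$. The surface $S$ is a weighted hypersurface, so the two-dimensional case of Theorem~\ref{thm:ci} gives (P) and (G) along the direction $c_1$. The proofs of Lemma~\ref{lem:phase} and Proposition~\ref{prop:even} now give an isomorphism $H'[u]\cong\cH'$ with all the properties listed there. In particular, $\varepsilon(c_1)=\lambda_0$. Extend it by an isometry $E\cong E'$ of the root lattices of type $\mathrm{E}_{9-d}$. We obtain a horizontal isomorphism $\Phi$.

The Seifert form equals $-\chi$ on both summands, because the thimble $\RR_{>0}^2$ has square $-1$ and a component of the fiber has square $-2$. Both $H_2(R,F;\ZZ)$ and $K^0(S)$ are unimodular overlattices of the orthogonal sum of $\mathrm{E}_{9-d}$ and $\langle\cO_S,\cO_S(K_S),\cO_\pt\rangle$. Each summand has discriminant $\pm d$. For $d\leqslant2$ such an overlattice is unique, so the two lattices coincide.

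To see that $\Phi$ is multiplicative modulo $u$, it remains to show that the trace of a product of three elements of $E'$ vanishes. The class of a component is supported on that component, and so it vanishes somewhere on the connected critical locus over $\lambda_0$. Hence all elements of $E'$ are nilpotent. Let $C$ be a multiple component. Then $dh$ vanishes along $C$, so the projection $T_R|_C\to N_C$ gives a ring homomorphism
$$
\Jac^0\to H^0(\cO_C)\oplus H^1(N_C)\cong\CC[\epsilon]/(\epsilon^2).
$$
The pairing with $[C]$ is a multiple of the coefficient of $\epsilon$. So $\mathrm{tr}(\alpha\beta[C])=0$ for all $\alpha,\beta\in E'$. For $d=1$, the multiple components span $E'$, and we are done. For $d=2$, there are two simple components $C_0$ and $C_1$. They are disjoint, and $[C_0]+[C_1]$ is a combination of multiple components. So $\mathrm{tr}([C_0]^3)=-\mathrm{tr}([C_0]^2[C_1])=0$. This completes the proof of Main Theorem.

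\appendix

\section{Compactifications in families}
\label{sec:appendix}

\subsection{Reflexive Newton polytopes.}

An \emph{$A$-polynomial} is a Laurent polynomial over $\CC[M]$ with invertible vertex coefficients that, up to a monomial factor and in suitable coordinates, has the form $1+cx$ or $y+g(x)$. It is \emph{linear} in the first case, and also when $\deg g=1$. A facet is \emph{plain} if its polynomial is a product of linear $A$-polynomials. The following lemma is a relative version of Przyjalkowski's construction \cite{P17}.

\begin{lemma}
\label{lem:reflexive}
Suppose that $f_1$ is standard and $f_q$ has a reflexive Newton polytope. Suppose that its facet polynomials are products of $A$-polynomials, and its edge polynomials are products of binomials. Assume that every edge of length at least $2$ satisfies one of the following conditions.
\begin{itemize}
\item[(a)] Its polynomial is a power of one binomial, and either it lies on a plain facet or its dual edge has length at least $2$.
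\item[(b)] Its dual edge has length $1$, one adjacent facet is plain, and the other has a single factor.
\item[(c)] Its dual edge has length $2$, and both adjacent facets have a single factor.
\end{itemize}
Then $f_q$ satisfies (S).
\end{lemma}

\begin{proof}
Let $W$ be the smooth projective toric threefold given by a unimodular triangulation of the boundary of the dual polytope, and let $\Delta=\sum\Delta_i$ be its toric boundary. Then $f_q$ is a section of $\cO_W(\Delta)$. Let $C_i$ be its divisor of zeros on $\Delta_i$. If $\Delta_i$ corresponds to a facet of the Newton polytope, then $C_i$ is a sum of smooth curves, one for each factor. If it corresponds to an edge, then $C_i$ is a sum of fibers of a ruling. Otherwise $C_i=0$. These curves are smooth over $M$ and miss the triple points of $\Delta$. They are transversal to the double curves, except possibly for a non-linear factor along its long edge.

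Blow up a component $C$ of $C_i$ that is transversal to the double curves, and replace $\Delta$ by its proper transform. Then $\Delta$ is still a relative normal crossing divisor, it is the polar divisor of $\Omega$, and $f_q$ is a section of $\cO(\Delta)$. The divisor $C_i$ becomes $C_i-C$. A neighboring surface $\Delta_j$ is blown up in the section $C\cap\Delta_j$, and $C_j$ becomes its total transform minus the exceptional curve.

We claim that the new $C_j$ is again a sum of curves that are smooth over $M$. For an edge of length $1$ and in case (a), every component of $C_j$ either contains this section or misses it. In cases (b) and (c), we only use such a blow up when $\Delta_j$ is a facet with a single factor. Then $C_j$ is one smooth curve, which contains the section. This proves the claim.

First remove in this way all $C_i$ that correspond to edges and to plain facets. After that, no base points remain over the edges of length at least $2$. So the remaining curves are transversal to the double curves, and we remove them too. Now $f_q$ is a morphism to $\PP^1$ whose fiber over $\infty$ is $\Delta$, and it has no critical points in a punctured neighborhood of $\Delta$. The complement of $\Delta$ is the required family, by Remark~\ref{rem:flops}.
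\end{proof}

\subsection{Sums of two terms.}

\begin{lemma}
\label{lem:mmp}
Let $f_q=q_1m_1+q_2m_2$, where $f_1$ is standard. Let $W$ be a smooth projective compactification of $(\CC^*)^3$, and let $\Delta\subset W$ be a simple normal crossing divisor outside which $m_1$ and $m_2$ are invertible. Suppose that $m=m_1/m_2$ has non-zero order along every polar component of $m_1$ and of $m_2$. Then $f_q$ satisfies (S).
\end{lemma}

\begin{proof}
Near a pole of $m_1$ or $m_2$, there are analytic coordinates in which $\Delta$ is a union of coordinate planes and $m$ is a non-constant monomial. Blow up strata of $\Delta$ until $m_1$, $m_2$ and $m$ become morphisms to $\PP^1$. At a pole where $m$ is finite and non-zero, it is a non-trivial character of a local toric stratum. So $\eta=q_1m+q_2$ can be used as a coordinate together with the equations $\xi_i$ of the components of $\Delta$. Thus, near the polar locus and for all $q$, the function $f_q$ is a unit times $\xi^{-\alpha}$ or $\eta\xi^{-\alpha}$.

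Repeatedly blowing up the curves $\eta=\xi_i=0$, we get a smooth projective family $\mathcal{W}\to M$ on which $f_q$ is a morphism to $\PP^1$ whose fiber over $\infty$ has relative normal crossings. In particular, the critical values of $f_q$ on $\mathcal{W}$ are locally bounded.

Multiplying $q_1$ and $q_2$ by a common factor only rescales $f_q$, so we may work over the curve $q_2=1$. The threefold $\mathcal{W}_1$ is rational, so its divisor classes extend over an \'etale neighborhood $B$ of $1$. Run the minimal model program for $\mathcal{W}$ over $B\times\PP^1$. By \cite[Theorem~4.1]{dFH}, it restricts to a minimal model program for $\mathcal{W}_1$ over $\PP^1$. Let $\cY$ be the part of the result that lies over $B\times\CC$. Then $\cY_1$ differs from $Y$ by flops, so it is smooth \cite{Ko89}. Over regular values the program only contracts families of $(-1)$-curves, so no new critical values appear. Hence $\cY\to B$ is smooth after shrinking $B$, and the critical locus is proper over $B$.

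Finally, the poles of $\Omega$ are toric valuations, and $f_q$ has a pole along each of them. So the divisor of $\Omega$ on $\cY$ is effective. It is relatively nef and misses the general fiber, so it is a combination of whole fibers. But every fiber has a component that comes from $(\CC^*)^3$, and $\Omega$ does not vanish there. So this divisor is zero.
\end{proof}

\begin{thebibliography}{DHKOP}

\bibitem[AGIS]{AGIS} M.~Abouzaid, S.~Ganatra, H.~Iritani, N.~Sheridan, \emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. \textbf{24} (2020).

\bibitem[ACGK]{ACGK} M.~Akhtar, T.~Coates, S.~Galkin, A.~Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA \textbf{8} (2012).

\bibitem[Ba]{Ba} V.~Batyrev, \emph{Toric degenerations of Fano varieties and constructing mirror manifolds}, The Fano Conference, Univ. Torino, 2004.

\bibitem[CL]{CL} K.~Chan, S.-C.~Lau, \emph{Open Gromov--Witten invariants and superpotentials for semi-Fano toric surfaces}, Int. Math. Res. Not. (2014).

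\bibitem[CLLT]{CLLT} K.~Chan, S.-C.~Lau, N.~C.~Leung, H.-H.~Tseng, \emph{Open Gromov--Witten invariants, mirror maps, and Seidel representations for toric manifolds}, Duke Math. J. \textbf{166} (2017).

\bibitem[CP]{CP} I.~Cheltsov, V.~Przyjalkowski, \emph{Katzarkov--Kontsevich--Pantev Conjecture for Fano threefolds}, arXiv:1809.09218.

\bibitem[CCGK]{CCGK} T.~Coates, A.~Corti, S.~Galkin, A.~Kasprzyk, \emph{Quantum periods for $3$-dimensional Fano manifolds}, Geom. Topol. \textbf{20} (2016).

\bibitem[CCIT]{CCIT} T.~Coates, A.~Corti, H.~Iritani, H.-H.~Tseng, \emph{Some applications of the mirror theorem for toric stacks}, Adv. Theor. Math. Phys. \textbf{23} (2019).

\bibitem[CG]{CG} T.~Coates, A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. \textbf{165} (2007).

\bibitem[dFH]{dFH} T.~de Fernex, C.~Hacon, \emph{Deformations of canonical pairs and Fano varieties}, J. Reine Angew. Math. \textbf{651} (2011).

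\bibitem[DHKOP]{DHKOP} C.~Doran, A.~Harder, L.~Katzarkov, M.~Ovcharenko, V.~Przyjalkowski, \emph{Modularity of Landau--Ginzburg models}, arXiv:2307.15607.

\bibitem[Ga]{Ga} S.~Galkin, \emph{Small toric degenerations of Fano threefolds}, arXiv:1809.02705.

\bibitem[GGI]{GGI} S.~Galkin, V.~Golyshev, H.~Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. \textbf{165} (2016).

\bibitem[GI]{GI} S.~Galkin, H.~Iritani, \emph{Gamma conjecture via mirror symmetry}, arXiv:1508.00719.

\bibitem[Gi]{Gi} A.~Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. \textbf{160} (1998).

\bibitem[GZ]{GZ} V.~Golyshev, D.~Zagier, \emph{Proof of the gamma conjecture for Fano $3$-folds of Picard rank $1$}, Izv. Math. \textbf{80} (2016).

\bibitem[Ha]{Ha} A.~Harder, \emph{Hodge numbers of Landau--Ginzburg models}, arXiv:1708.01174.

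\bibitem[HL]{HL} A.~Harder, S.~Lee, \emph{Irregular Hodge numbers of stacky Clarke mirror pairs}, arXiv:2408.09016.

\bibitem[ILP]{ILP} N.~Ilten, J.~Lewis, V.~Przyjalkowski, \emph{Toric degenerations of Fano threefolds giving weak Landau--Ginzburg models}, J. Algebra \textbf{374} (2013).

\bibitem[I09]{I09} H.~Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. \textbf{222} (2009).

\bibitem[I11]{I11} H.~Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem[I23]{I23} H.~Iritani, \emph{Mirror symmetric Gamma conjecture for Fano and Calabi--Yau manifolds}, arXiv:2307.15940.

\bibitem[IX]{IX} H.~Iritani, J.~Xiao, \emph{Extremal transition and quantum cohomology: examples of toric degeneration}, arXiv:1504.05013.

\bibitem[KKP08]{KKP08} L.~Katzarkov, M.~Kontsevich, T.~Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. \textbf{78} (2008).

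\bibitem[KKP17]{KKP17} L.~Katzarkov, M.~Kontsevich, T.~Pantev, \emph{Bogomolov--Tian--Todorov theorems for Landau--Ginzburg models}, J. Differential Geom. \textbf{105} (2017).

\bibitem[Ko86]{Ko86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986).

\bibitem[Ko89]{Ko89} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989).

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[LR]{LR} A.-M.~Li, Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau $3$-folds}, Invent. Math. \textbf{145} (2001).

\bibitem[MM]{MM} S.~Mori, S.~Mukai, \emph{Classification of Fano $3$-folds with $B_2\geqslant2$}, Manuscripta Math. \textbf{36} (1981); erratum, \textbf{110} (2003).

\bibitem[P13]{P13} V.~Przyjalkowski, \emph{Weak Landau--Ginzburg models for smooth Fano threefolds}, Izv. Math. \textbf{77} (2013).

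\bibitem[P17]{P17} V.~Przyjalkowski, \emph{Calabi--Yau compactifications of toric Landau--Ginzburg models for smooth Fano threefolds}, Sb. Math. \textbf{208} (2017).

\bibitem[P26]{P26} V.~Przyjalkowski, \emph{Landau--Ginzburg models for Fano threefolds of Picard rank one and exceptional collections}, arXiv:2601.16497.

\bibitem[RS]{RS} T.~Reichelt, C.~Sevenheck, \emph{Non-affine Landau--Ginzburg models and intersection cohomology}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017).

\bibitem[S99]{S99} C.~Sabbah, \emph{On a twisted de Rham complex}, Tohoku Math. J. \textbf{51} (1999).

\bibitem[S08]{S08} C.~Sabbah, \emph{Fourier--Laplace transform of a variation of polarized complex Hodge structure}, J. Reine Angew. Math. \textbf{621} (2008).

\end{thebibliography}

\end{document}
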